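\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\UU}{\mathrm U}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cusp}{\mathrm{cusp}}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\title[The exact range of the Hodge type theorem]{The exact range of the Hodge type theorem for arithmetic manifolds associated to orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

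\begin{document}

\begin{abstract}
Consider the congruence manifolds attached to a quadratic form of signature $(p,q)$, with $m=p+q\geq4$, and a local system of highest weight $\lambda_1\geq\dots\geq\lambda_n\geq0$. Bergeron, Millson and Moeglin proved that special cycles span the cuspidal cohomology of refined Hodge type $n\times q$ if $p>2n$ and $m-1>3n$. They conjectured that this fails otherwise. We prove that special cycles span at every level if and only if $p>2n$ and no $m-2n-1$ of the $\lambda_i$ are equal. For weights with distinct entries the theorem thus extends from a third of the dimension up to the middle. The conjecture is true for trivial coefficients, in every signature and for every form, and false for general coefficients. The proof uses Arthur's endoscopic classification.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $Y$ be a compact congruence hyperbolic $p$-manifold of simple type. A totally geodesic submanifold of codimension $n$, equipped with a parallel section of a local system $E$, has a class in $H^n(Y,E)$. Millson \cite{Mi} used such classes to prove non-vanishing theorems. Bergeron, Millson and Moeglin \cite{BMM} showed that they span $H^n(Y,E)$ when $n<p/3$, as a case of a theorem on $\SO(p,q)$. Their bound does not involve $E$. The true range does, and in this paper we determine it.

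\subsection{}\label{setting} Let $F$ be a totally real field with ring of adeles $\A$. Let $V$ be a quadratic space over $F$ of dimension $m=p+q\geq4$. We assume that $V$ has signature $(p,q)$, with $q\geq1$, at one real place $v_0$, and is positive definite at the others. Put
$$G=\SO(V),\qquad G_0=\SO_0(p,q),\qquad K_0=\SO(p)\times\SO(q),\qquad D=G_0/K_0 .$$
For a neat compact open subgroup $K\subset G(\A_f)$, let $\Gamma_K$ be the group of elements of $G(F)\cap K$ that lie in $G_0$ at $v_0$, and let $Y_K=\Gamma_K\backslash D$.

Fix an integer $n$ with $1\leq n\leq p/2$ and integers $\lambda_1\geq\dots\geq\lambda_n\geq0$. Let $E=E(\lambda)$ be the representation of $\SO(p,q)$ with highest weight $(\lambda_1,\dots,\lambda_n,0,\dots,0)$. A totally positive definite subspace $U\subset V$ of dimension $n$ defines a totally geodesic cycle of codimension $nq$ in $Y_K$. It is the image of the set $D_U$ of negative $q$-planes orthogonal to $U$. The harmonic projection to $E$ of a tensor in $U$ is a parallel section along it. These are the \emph{special cycles} with coefficients of Kudla--Millson and Funke--Millson \cite{KM,FM}. The invariant that governs our results is
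$$r(\lambda)=\text{the largest number of equal entries among }\lambda_1,\dots,\lambda_n .$$
Entries equal to zero are counted, so $r(\lambda)=n$ for trivial coefficients.

\begin{thm}\label{hyp}
Let $q=1$ and let $V$ be anisotropic. Special cycles span $H^n(Y_K,E(\lambda))$ for every $K$ if and only if $r(\lambda)<p-2n$.
\end{thm}

If the $\lambda_i$ are distinct, the condition is $n\leq p/2-1$. The first new case is $H^2(Y,\C^7)$ for hyperbolic $6$-manifolds.

\subsection{} When $q=2$, the manifolds $Y_K$ are connected Shimura varieties of complex dimension $p$, and special cycles are algebraic. The range of \cite{BMM} is $n<(p+1)/3$. The following statement reaches every even degree below the middle.

\begin{thm}\label{shim}
Let $q=2$ and let $V$ be anisotropic. If $2n<p$ and $\lambda_1>\dots>\lambda_n>0$, then special cycles span the whole of $H^{2n}(Y_K,E(\lambda))$.
\end{thm}

\subsection{A general theorem} Now let $q$ be arbitrary, and allow $V$ to be isotropic. Let $A(n,\lambda)$ be the Vogan--Zuckerman module with cohomology in $E$ that is attached to the Levi subgroup $\UU(1)^n\times\SO_0(p-2n,q)$. There are two such modules if $p=2n$. As in \cite{BMM}, we write $H^{n\times q}_{\cusp}(Y_K,E)$ for their contribution to $H^{nq}_{\cusp}(Y_K,E)$. Let
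$$Z(Y_K,E)\subset H^{n\times q}_{\cusp}(Y_K,E)$$
be the span of the projections of the classes of special cycles; see \S\ref{periods}.

The main theorem of \cite{BMM} says that these two spaces are equal if $p>2n$ and $m-1>3n$. Bergeron, Li, Millson and Moeglin \cite{BLMM} extended it to $L^2$-cohomology, in the same range. Conjecture 1.16 of \cite{BMM} predicts that the spaces differ if $p=2n$ or $m-1\leq3n$. Our main result is the following.

\begin{thm}\label{main}
For every $V$, $n$ and $\lambda$ as in \S\ref{setting}, the following are equivalent.
\begin{enumerate}
\item $Z(Y_K,E(\lambda))=H^{n\times q}_{\cusp}(Y_K,E(\lambda))$ for every $K$.
\item $p>2n$ and $m-1>2n+r(\lambda)$.
\end{enumerate}
When they fail, the codimension of $Z(Y_K,E(\lambda))$ is unbounded as $K$ shrinks.
\end{thm}

Since $r(\lambda)\leq n$, this contains the theorem of \cite{BMM}. It also settles the conjecture, read at sufficiently deep level.

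\begin{cor}
If $\lambda_1=\dots=\lambda_n$, in particular for trivial coefficients, Conjecture 1.16 of \cite{BMM} holds for every $V$. For any other $\lambda$ it fails whenever $p>2n$ and $2n+r(\lambda)<m-1\leq3n$, for instance for $(p,q)=(3n,1)$.
\end{cor}

We also identify the span outside the range of Theorem \ref{main}. Let $L(s,\pi\times\chi)$ be the complete standard $L$-function given by the doubling method.

\begin{thm}\label{span}
Suppose only that $p>2n$. Then $Z(Y_K,E)$ is the contribution to $H^{n\times q}_{\cusp}(Y_K,E)$ of those cuspidal representations $\pi$ for which $L(s,\pi\times\chi)$ has a pole at $s=m/2-n$ for some quadratic character $\chi$.
\end{thm}

\subsection{Organisation of the paper} Put
$$a=m-2n-1,$$
so that condition (2) reads $p>2n$ and $r(\lambda)<a$. The proof has three steps.

The first step is Theorem \ref{dictionary}. For $p>2n$, it says that special cycles detect $\pi$ exactly when a quadratic twist of $\pi$ has a non-zero theta lift to $\Mp_{2n}$. One implication is essentially \cite[Proposition 10.7]{BMM}. We give a proof, because for $q\leq n$ one must exclude a second family of harmonic polynomials that is not considered there. The other implication combines strong approximation with the usual relation between periods and Fourier coefficients of theta lifts, as in \cite{GJS}.

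The second step proves that (2) implies (1). Like \cite{BMM}, we look for a summand $\chi\boxtimes R_a$ in the Arthur parameter of $\pi$, with $\chi$ a character. There it is found by counting dimensions. Here we use the fact that every other summand of the parameter at $v_0$ occupies a run of equal entries of $\lambda$.

The third step constructs, whenever (2) fails, a cusp form none of whose twists is a theta lift. The idea of using a summand $\tau\boxtimes R_a$, with $\tau$ on $\GL(3)$, is from \cite[\S6]{BMM}, where it is offered as evidence under an anticipated multiplicity formula. An example for Bianchi groups is \cite[Proposition 15.14]{BMM}. The multiplicity formula has since been proved for some inner forms or some parameters \cite{Ta,CZ,Is}, but these results do not cover all our cases. We use stabilizing functions in the sense of Labesse \cite{La} instead. Two further points need an argument: cuspidality when $V$ is isotropic, and the signature $(2n,1)$, where the obstruction is a root number.

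\subsection{More comments} Like those of \cite{BMM}, our results rest on Arthur's book \cite{Ar}. The statements left open there are reduced in \cite{AG} to the twisted weighted fundamental lemma, for which see the preprint \cite{HD}. Theorem \ref{main} concerns complex cohomology. For $q=2$ and $\lambda=0$ we make no claim that the classes of the third step are rational, so they do not contradict the Hodge conjecture.

\part{Automorphic forms}

\section{Theta liftings}

\subsection{Notations} We write $[G]=G(F)\backslash G(\A)$. A cuspidal representation is an irreducible space of cusp forms. Quadratic characters $\chi$ of $F^*\backslash\A^*$ may be trivial. We view them as characters of $G(\A)$ through the spinor norm $\nu$. The discriminant character of $V$ is $\chi_V$.

Let $\Mp_{2k}$ be the metaplectic group if $m$ is odd and the symplectic group if $m$ is even. Fix a non-trivial character of $\A/F$. A Schwartz function $\phi$ on $V(\A)^k$ then has a theta series $\theta_\phi(g,g')$ on $\OO(V)(\A)\times\Mp_{2k}(\A)$. For a cuspidal representation $\pi$ of $G(\A)$, let $\Theta_k(\pi)$ be the span of the functions
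$$\Theta_k(\phi,f)(g')=\int_{[G]}\theta_\phi(g,g')\overline{f(g)}\,dg\qquad(f\in\pi).$$

\subsection{} The literature deals with $\OO(V)$, and the translation is as follows. Fix a reflection $\gamma\in\OO(V)(F)$. A change of variables gives $\Theta_k(\pi^\gamma)=\Theta_k(\pi)$. Let $\widetilde\Pi$ be the space of cusp forms on $\OO(V)(\A)$ all of whose translates restrict to elements of $\pi+\pi^\gamma$. It is stable under automorphic sign characters.

Let $f\in\pi$, and let $\widetilde K$ be the product, outside a large finite set of places, of the orthogonal groups of a lattice. Extend $f$ to $\OO(V)(F)G(\A)\widetilde K$ by invariance, and then by zero. This gives an element of $\widetilde\Pi$. If $\widetilde K$ fixes $\phi$, its theta integral is a positive multiple of $\Theta_k(\phi,f)$. Conversely, the theta integral of an element of $\widetilde\Pi$ is a finite sum of integrals over $[G]$. So $\Theta_k(\pi)$ is the usual theta lift of $\widetilde\Pi$.

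We may therefore quote the following results. In them $L(s,\pi)$ is the doubling $L$-function of any constituent of $\widetilde\Pi$. Its local factors depend only on the $\pi_v$, and $L(s,\pi\times\chi)$ means $L(s,\pi\otimes\chi)$.

\begin{prop}\label{theta}
\begin{enumerate}
\item \textup{(\cite{Ra})} If $\Theta_j(\pi)=0$ for all $j<k$, then $\Theta_k(\pi)$ is cuspidal.
\item \textup{(\cite{Moe,GJS}; see \cite[Proposition 2.7]{BMM})} Let $2k+2\leq m$. If the partial $L$-function $L^S(s,\pi)$ is holomorphic for $\mathrm{Re}(s)>m/2-k$ and has a pole at $m/2-k$, then $\Theta_k(\pi)\neq0$.
\item \textup{(\cite[\S\S9--10]{Ya})} Suppose $\Theta_j(\pi)=0$ for all $j<k$. If $2k+2\leq m$, then $\Theta_k(\pi)\neq0$ if and only if $L(s,\pi)$ has a pole at $m/2-k$. If $2k+1=m$ and $\Theta_k(\pi)\neq0$, then $L(1/2,\pi)\neq0$.
\end{enumerate}
\end{prop}

\begin{lem}\label{vanish}
Let $\pi$ be trivial at the real places $v\neq v_0$, and suppose that $\Theta_n(\pi\otimes\chi)=0$ for every quadratic $\chi$. Let $U\subset V$ be totally positive definite of dimension $n$. Put $H=\SO(U^\perp)$, and let $H_0$ be the identity component of $H(F_{v_0})$. Then
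$$\int_{\Gamma\backslash H_0}f(hg)\,dh=0$$
for all $f\in\pi$, all $g\in G(\A)$ and all small enough congruence subgroups $\Gamma\subset H(F)\cap H_0$.
\end{lem}

\begin{proof}
Let $x\in V^n$ be a basis of $U$. By Witt's theorem, the $n$-tuples with the same Gram matrix form one $G(F)$-orbit. The corresponding Fourier coefficient of $\Theta_n(\phi,f\chi)$ at $g'=1$ is therefore
$$\int_{H(\A)\backslash G(\A)}\phi(g^{-1}x)\int_{[H]}\overline{f(hg)}\chi(hg)\,dh\,dg .$$
It vanishes for all $\phi$, and the orbit $G(\A)x$ is closed in $V(\A)^n$. Hence
\begin{equation}\label{chiperiod}
\int_{[H]}f(hg)\chi(h)\,dh=0\qquad\text{for all }f,\ g,\ \chi .
\end{equation}

Let $K_H\subset H(\A_f)$ be a compact open subgroup fixing $h\mapsto f(hg)$, and put $\Omega=H(F)H(F_\infty)^0K_H$. We claim that
$$\Omega=\{h\in H(\A):\nu(h)\in F^*\nu(K_H)\A^{*2}\}.$$
One inclusion is clear. For the other, let $\nu(h)=c\,\nu(k)$ modulo squares, with $c\in F^*$ and $k\in K_H$. Then $c$ is positive at the places where $U^\perp$ is definite. Since $m\geq4$, we have $\dim U^\perp\geq3$, so $c$ is the spinor norm of some $h_1\in H(F)$ \cite[101:8]{OM}. Thus $h_1^{-1}hk^{-1}$ lifts to $\mathrm{Spin}(U^\perp)(\A)$. Every simple factor of this group is non-compact at $v_0$, and strong approximation gives $h\in\Omega$.

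So $\Omega$ is the inverse image of an open subgroup of the compact group $\A^*/F^*\A^{*2}$. Its characteristic function is a linear combination of characters $\chi$. By \eqref{chiperiod}, the integral of $f(hg)$ over $H(F)\backslash\Omega$ vanishes. That integral is a positive multiple of the one in the statement.
\end{proof}

\section{Arthur's theory}

\subsection{Global parameters}\label{param} Put $\ell=[m/2]$, and let $R_b$ be the irreducible representation of $\SL_2(\C)$ of dimension $b$. A \emph{parameter} for $G$ is a formal sum of distinct terms
$$\Psi=\mu_1\boxtimes R_{b_1}\boxplus\dots\boxplus\mu_k\boxtimes R_{b_k},\qquad\textstyle\sum d_ib_i=2\ell,$$
where $\mu_i$ is a self-dual cuspidal representation of $\GL(d_i,\A)$. If $m$ is odd, every term is symplectic. If $m$ is even, every term is orthogonal and the determinant is $\chi_V$.

Every representation $\pi$ in the discrete spectrum of $G$ has a unique parameter $\Psi$ giving its Satake parameters at almost all places. At real places, $\pi_v$ and $\Psi_v$ have the same infinitesimal character. See \cite{Ar} and, for groups that are not quasi-split, \cite[\S3]{BMM} and \cite{CZ,Is}. The parameter of $\pi\otimes\chi$ is $\Psi\otimes\chi$. Discrete representations of $\Mp_{2k}$ have parameters too \cite{Ar,GI}. The next lemma is well known; compare \cite{Wu}.

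\begin{lem}\label{summand}
If $2k+2\leq m$ and $\Theta_k(\pi\otimes\chi)\neq0$, then the parameter $\Psi$ of $\pi$ contains $\chi\boxtimes R_b$ for some $b\geq m-2k-1$.
\end{lem}

\begin{proof}
We may take $k$ minimal, so that the lift is cuspidal. Let $\Psi'$ be the parameter of an irreducible summand. By the unramified theta correspondence, $\Psi\otimes\chi$ and $(\Psi'\otimes\chi_V)\boxplus1\boxtimes R_{m-2k-1}$ have the same Satake parameters at almost all places. They are equal by \cite{JS}.
\end{proof}

\subsection{The stable trace formula} Let $G^*$ be the quasi-split inner form of $G$. If $m$ is even, we only use test functions $f=\otimes f_v$ in which each $f_v$ is invariant under conjugation by the reflection $\gamma$. We then identify local representations that are conjugate under $\gamma$. For a parameter $\Psi$ we have
\begin{equation}\label{stf}
\sum_{\pi}m(\pi)\,\mathrm{trace}\,\pi(f)=\sum_{(H,\Psi^H)}c(H,\Psi^H)\prod_vf_v^H(\Psi_v^H),\qquad c(G^*,\Psi)\neq0 .
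\end{equation}
On the left, $\pi$ runs over the discrete representations with parameter $\Psi$, and $m(\pi)$ is the multiplicity. On the right, $H$ runs over the elliptic endoscopic data of $G$, and $\Psi^H$ over the parameters of $H$ that map to $\Psi$. The sum is finite. The factor $f_v^H(\Psi_v^H)$ is Arthur's stable character evaluated on the transfer of $f_v$.

This identity is the stabilization \cite{Ar0}, restricted to one family of Satake parameters, combined with the stable multiplicity formula for the quasi-split groups $H$ \cite[Lemma 3.3.1, Theorem 4.1.2]{Ar}. Compare \cite[Appendix]{BMM} and \cite[\S4]{Ta}. Proper Levi subgroups do not contribute: the transfer to $\GL(2\ell)$ of one of their discrete representations has a summand that is repeated or is not self-dual.

Let $v$ be finite. We call $\Psi_v$ \emph{co-discrete} if it is trivial on the $\SL_2$ of the Weil--Deligne group and is a sum of distinct irreducible representations, all symplectic if $m$ is odd and all orthogonal if $m$ is even.

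\begin{lem}\label{stabilizing}
If $\Psi_v$ is co-discrete, there is a test function $f_v$ on $G(F_v)$ with $f_v^{G^*}(\Psi_v)\neq0$ whose transfer to every $H\neq G^*$ in \eqref{stf} is zero.
\end{lem}

\begin{proof}
Exchanging the two copies of $\SL_2$ turns $\Psi_v$ into a discrete Langlands parameter. The packet of $\Psi_v$ for $G^*(F_v)$ consists of the Aubert duals of the discrete series with that parameter, and the stable character is their sum with signs \cite{Xu,AG}. On regular elliptic elements, Aubert duality changes a character only by a sign. Discrete series characters are linearly independent there, by the orthogonality relations. So the stable character, made invariant under the outer automorphism if $m$ is even, is non-zero at some strongly regular elliptic element.

Elliptic tori transfer to all inner forms \cite[\S10]{Ko}. So this element comes from an anisotropic maximal torus $T$ of $G$ over $F_v$. Let $\Omega$ be a compact open neighbourhood of it in $T(F_v)$, consisting of strongly regular elements, on which the stable character is constant. Choose $f_v$ with orbital integral $1$ at the elements stably conjugate to an element of $\Omega$, and $0$ elsewhere. Weyl's integration formula gives $f_v^{G^*}(\Psi_v)\neq0$.

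The stable orbital integrals of $f_v^H$ are multiples of the $\kappa$-orbital integrals of $f_v$ along $T$. Here $\kappa$ is the character defined by the endoscopic element $s$, which lies in the group of Galois invariants of $\widehat T$. That group is finite, because $T$ is anisotropic. If $H\neq G^*$, then $s$ is not central. So $\kappa$ is a non-trivial character of the finite group that indexes the conjugacy classes in a stable class \cite{Ko}. The orbital integrals of $f_v$ are constant on stable classes, so its $\kappa$-orbital integrals vanish. If $m$ is even, we finally replace $f_v$ by $f_v+f_v^\gamma$.
\end{proof}

\part{Local computations}

\section{Cohomological Arthur packets}

\subsection{Notations}\label{VZ} Let $V_+=\C^p$ and $V_-=\C^q$. The complexified Cartan decomposition of $G_0$ is $\g=\mathfrak k\oplus\p$, with $\p=V_+\otimes V_-$. The module $A(n,\lambda)$ is attached to a $\theta$-stable parabolic subalgebra $\mathfrak l\oplus\mathfrak u$ with $\mathfrak u\cap\p=I\otimes V_-$, where $I\subset V_+$ is isotropic of dimension $n$. Its infinitesimal character is
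$$\Lambda_i=\lambda_i+\frac m2-i\qquad(1\leq i\leq\ell),$$
where $\lambda_i=0$ for $i>n$. Note that $\Lambda_n\geq(a+1)/2$, and that the $\Lambda_i$ with $i>n$ are $(a-1)/2,(a-3)/2,\dots$. We put $\Lambda_{i,v_0}=\Lambda_i$, and $\Lambda_{i,v}=m/2-i$ at the other real places.

An irreducible representation of $\SO(p,q)$ is \emph{of type $(n,\lambda)$} if its restriction to $G_0$ contains $A(n,\lambda)$. This property is preserved by quadratic twists and by conjugation under $\OO(p,q)$. Such a representation is tempered if $p=2n$ or $(p,q)=(2n+1,1)$.

If $p>2n$, the restriction to $G_0$ is irreducible. Its lowest $K_0$-type $W$ is trivial on $\SO(q)$ and has highest weight $(\lambda_1+q,\dots,\lambda_n+q,0,\dots,0)$ for $\SO(p)$. The space $\Hom_{K_0}(\wedge^{nq}\p\otimes E^*,A(n,\lambda))$ is then a line, and its elements factor through the unique copy of $W$ in $\wedge^{nq}\p\otimes E^*$. See \cite{VZ} and \cite[\S5]{BMM}.

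\subsection{The Adams--Johnson packets} For a positive $t\in\frac12\Z$, let $\delta(t)$ be the representation of the Weil group $W_\R$ induced from $z\mapsto(z/|z|)^{2t}$. Let $v$ be real, and let $\Psi$ have infinitesimal character $(\Lambda_{i,v})$ at $v$. The exponents of the $\mu_{i,v}$ then lie in $\frac12\Z$. They have absolute value less than $1/2$ by \cite{JS}, so they vanish. Regularity gives
\begin{equation}\label{AJ}
\Psi_v=\bigoplus_j\delta(t_j)\boxtimes R_{c_j}\ \oplus\ \psi_0,\qquad
\psi_0=\begin{cases}\epsilon\boxtimes R_{m_0-1}&(m\text{ odd}),\\ \epsilon\boxtimes R_{m_0-1}\oplus\epsilon'&(m\text{ even}).\end{cases}
\end{equation}
Here $m_0=m-2\sum c_j$, the characters $\epsilon,\epsilon'$ are quadratic, and $\psi_0=0$ if $m_0\leq1$.

Consider all the Levi subgroups
$$\prod_j\UU(p_j,q_j)\times\SO(p_0,q_0)\subset G(F_v),\qquad p_j+q_j=c_j,\quad p_0+q_0=m_0,$$
with the factors ordered by decreasing $t_j$. The parameter $\Psi_v$ determines a unitary character of each. Let $\Pi(\Psi_v)$ be the set of irreducible representations cohomologically induced from these characters. For $v\neq v_0$ it consists of the trivial representation. We use the following fact.

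\smallskip
\emph{Each distribution $f_v\mapsto f_v^H(\Psi_v^H)$ is a linear combination of the characters of the members of $\Pi(\Psi_v)$. For $H=G^*$, every member has a non-zero coefficient.}
\smallskip

Indeed, Arthur's stable characters of the quasi-split groups $H$ are those of Adams and Johnson \cite[Th\'eor\`eme 1.1]{AMR}, and their transfer to $G(F_v)$ is computed in \cite[Theorem 2.21]{AJ}. See also \cite{MR}.

\begin{lem}\label{packet}
Let $\Psi_{v_0}$ be as in \eqref{AJ}.
\begin{enumerate}
\item Let $p>2n$. Then $\Pi(\Psi_{v_0})$ contains a representation of type $(n,\lambda)$ if and only if $m_0=a+1$. In that case $c_j\leq r(\lambda)$ for all $j$.
\item Let $p=2n$ or $(p,q)=(2n+1,1)$. If $\Psi_{v_0}$ is trivial on $\SL_2(\C)$, then $\Pi(\Psi_{v_0})$ contains a representation of type $(n,\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A Vogan--Zuckerman module determines $\mathfrak l\cap\p$ up to conjugacy; compare \cite[Lemma 6.7]{BMM}. For the Levi subgroup above, the real points of $\mathfrak l\cap\p$ form the block diagonal subspace
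$$\bigoplus_j\Hom_\C(\C^{q_j},\C^{p_j})\oplus\Hom_\R(\R^{q_0},\R^{p_0})\subset\Hom_\R(\R^q,\R^p).$$
Its elements of rank one span the last block. For $A(n,\lambda)$ they span $\Hom_\R(\R^q,\R^{p-2n})$, which is non-zero. So $(p_0,q_0)=(p-2n,q)$ and $m_0=a+1$. Conversely, if $m_0=a+1$, the choice $q_j=0$ for all $j\neq0$ gives $\mathfrak u\cap\p=I\otimes V_-$.

If $m_0=a+1$, then $\psi_0$ accounts for the $\Lambda_i$ with $i>n$. The segments
$$t_j+\tfrac{c_j-1}2,\ t_j+\tfrac{c_j-3}2,\ \dots,\ t_j-\tfrac{c_j-1}2$$
therefore partition $\{\Lambda_1,\dots,\Lambda_n\}$. Now $\Lambda_i-\Lambda_{i+1}=1$ if and only if $\lambda_i=\lambda_{i+1}$. Hence $c_j\leq r(\lambda)$.

(2) All the $c_j$ are equal to $1$. Take $(p_j,q_j)=(1,0)$ for the $n$ largest $t_j$, and $(0,1)$ for the others. Again $\mathfrak u\cap\p=I\otimes V_-$.
\end{proof}

\begin{prop}\label{global}
Let $\Psi$ be a parameter with infinitesimal character $(\Lambda_{i,v})$ at each real place $v$.
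\begin{enumerate}
\item If $\pi$ is discrete with parameter $\Psi$, then $\pi_{v_0}\in\Pi(\Psi_{v_0})$.
\item Let $S$ be a non-empty finite set of finite places containing all those where $G$ is not quasi-split. If $\Psi$ is co-discrete at each place of $S$, then every member of $\Pi(\Psi_{v_0})$ is the component at $v_0$ of a discrete $\pi$ with parameter $\Psi$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) In \eqref{stf}, fix each $f_v$ with $v\neq v_0$ so that its trace is non-negative on all unitary representations and positive on $\pi_v$. As a distribution in $f_{v_0}$, the left side is a combination of irreducible characters with non-negative coefficients, in which $\pi_{v_0}$ occurs. The right side only involves $\Pi(\Psi_{v_0})$. We conclude by linear independence of characters.

(2) Choose $f_{v_0}$ with trace $1$ on the given member and $0$ on the other members. Take $f_v=1$ at the other real places. For $v\in S$, take $f_v$ from Lemma \ref{stabilizing}. At the remaining places $G$ is quasi-split. There the stable character of $\Psi_v$ is non-zero, since it transfers to a twisted character of $\GL(2\ell)$. So we can choose $f_v$ with $f_v^{G^*}(\Psi_v)\neq0$, equal to the unit of the spherical algebra for almost all $v$.

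The right side of \eqref{stf} reduces to the term $(G^*,\Psi)$, which is non-zero. Hence $\mathrm{trace}\,\pi(f)\neq0$ for some discrete $\pi$ with parameter $\Psi$. By (1), $\pi_{v_0}$ is the given member.
\end{proof}

The next lemma will give cuspidality. We write $\times$ and $\rtimes$ for normalized parabolic induction to linear and to orthogonal groups.

\begin{lem}\label{exponents}
Let $p>2n$ and $p>q$. Suppose that a representation $\pi_0$ of type $(n,\lambda)$ embeds in $\xi|\det|^s\rtimes\pi'$, where $\xi$ is an irreducible tempered representation of $\GL(d,\R)$, $s<0$, and $\pi'$ has finite length. Then every coordinate of the infinitesimal character of $\xi|\det|^s$ has absolute value at most $(a-1)/2$.
\end{lem}

\begin{proof}
Call an irreducible representation of a real general linear group \emph{negative} if all its Langlands exponents have negative real part. By the Langlands classification, in terms of submodules, an irreducible representation of $\SO(p-k,q-k)$ embeds in $\Xi\rtimes\pi_t$ for a unique pair with $\Xi$ negative and $\pi_t$ tempered. The real exponents of a constituent of a standard module lie in the convex hull of the Weyl orbit of those of the module \cite[IV.4.13]{BW}. So every constituent of a product of negative representations is negative.

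We may replace $\pi'$ by an irreducible subquotient. Embed it in $\Xi'\rtimes\pi_t$ as above. Then $\pi_0$ embeds in $\Xi\rtimes\pi_t$ for some constituent $\Xi$ of $\xi|\det|^s\times\Xi'$. As $\Xi$ is negative, $(\Xi,\pi_t)$ is the Langlands datum of $\pi_0$.

By \cite[Theorem 6.16]{VZ}, that datum comes from the Levi subgroup $\GL(1)^k\times\SO(p-k,q-k)$, where $k=\min(p-2n,q)$. Its exponent is, up to sign, the half sum of the positive restricted roots of $\SO(p-2n,q)$, which is $(\frac{a-1}2,\frac{a-3}2,\dots)$. So the infinitesimal character of $\Xi$ has coordinates of absolute value at most $(a-1)/2$. They include those of $\xi|\det|^s$.
\end{proof}

\section{The classes of Funke and Millson}

\subsection{The Fock model}\label{fock} In this section $p>2n$. Let $k\leq n$. Write $\g'$ for the complexified Lie algebra of $\Mp_{2k}(\R)$, and $K'$ for its maximal compact subgroup. The Fock model of the Weil representation is
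$$\mathcal P=\mathrm{Sym}(V_+\otimes\C^k)\otimes\mathrm{Sym}(V_-\otimes(\C^k)^*),$$
with the natural action of $K'$ twisted by $\det^{(p-q)/2}$. Let $\mathcal H_\pm$ be the spaces of pluriharmonic polynomials in the two factors. By \cite[Proposition 3.1]{Ho} and \cite{KV},
\begin{equation}\label{howe}
\mathcal P=U(\g')(\mathcal H_+\otimes\mathcal H_-),\qquad
\mathcal H_+=\bigoplus_\kappa S_\kappa(\C^k)\otimes S_{[\kappa]}(V_+),
\end{equation}
and
$$\mathcal H_-^{\SO(q)}=\C\oplus\wedge^q(\C^k)^* .$$
Here $\kappa$ runs over the partitions with at most $k$ parts. The representations $S_\kappa(\C^k)$ of $\GL(k)$ and $S_{[\kappa]}(V_+)$ of $\SO(p)$ are irreducible with highest weight $\kappa$. The summand $\wedge^q(\C^k)^*$ is spanned by determinants, and is zero if $q>k$.

For $k=n$, let $\mathcal F$ be the $W$-isotypic part of $\mathcal H_+\otimes\C$. It is the irreducible $K'\times K_0$-module $(S_\lambda(\C^n)\otimes\det^{m/2})\otimes W$. The Funke--Millson cocycle \cite{FM} is a $K_0$-equivariant map
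$$\varphi_{nq,[\lambda]}:S_\lambda(\C^n)\otimes\wedge^{nq}\p\otimes E^*\to\mathcal P .$$
It maps $S_\lambda(\C^n)\otimes W$ isomorphically onto $\mathcal F$ \cite[Propositions 7.19 and 7.25]{BMM}.

\begin{prop}\label{dirac}
Let $\sigma$ be a unitary $(\g',K')$-module. Let $T:\mathcal P\otimes\overline{A(n,\lambda)}\to\sigma$ be non-zero, $(\g,K_0)$-invariant and $(\g',K')$-equivariant. Then $k=n$, and $T$ is non-zero on $\mathcal F\otimes\overline W$.
\end{prop}

\begin{proof}
As $W$ generates $A(n,\lambda)$, the map $T$ is non-zero on $\mathcal P\otimes\overline W$. By \eqref{howe}, it stays non-zero if we replace $\mathcal P$ by the $W$-isotypic part of $\mathcal H_+\otimes\mathcal H_-$. The highest weight of $W$ has $n$ non-zero entries. So $k=n$, and this isotypic part is
$$\mathcal F\oplus\big(\mathcal F\otimes\wedge^q(\C^n)^*\big).$$
Suppose that $T$ is non-zero on the second summand. By Pieri's rule, its image contains a $K'$-type of highest weight
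$$\kappa_i=\lambda_i+\tfrac m2-e_i,\qquad e_i\in\{0,1\},\quad\textstyle\sum e_i=q .$$

By the correspondence of infinitesimal characters \cite{Pr}, the Casimir element of $\g'$ acts on the image of $T$ through the infinitesimal character $(\Lambda_1,\dots,\Lambda_n)$. Write the Casimir element with the lowering operators $X_{-\alpha}$ on the right, $\alpha$ running over the positive non-compact roots. Evaluating it on a unit vector $u$ of the $K'$-type gives Parthasarathy's inequality
$$\sum_{i=1}^n(\kappa_i-i)^2-\sum_{i=1}^n\Lambda_i^2=\sum_\alpha\|X_{-\alpha}u\|^2\geq0,$$
for suitably normalized $X_{-\alpha}$. But $\kappa_i-i=\Lambda_i-e_i$ and $\Lambda_i\geq m/2-n\geq1$. So the left side is negative, a contradiction.
\end{proof}

\part{Geometry of arithmetic manifolds}

\section{Special cycles}

\subsection{Notations} Let $\widehat D=\SO(p,q)/K_0$ be the space of oriented negative $q$-planes, and put
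$$X_K=G(F)\backslash\big(\widehat D\times G(\A_f)/K\big).$$
The image of $D\times\{1\}$ is the component $Y_K$. Let $\mathcal A$ be the set of cuspidal representations of $G(\A)$ that are of type $(n,\lambda)$ at $v_0$ and trivial at the other real places. Put
$$H(\pi)=\Hom_{K_0}(\wedge^{nq}\p\otimes E^*,\pi),\qquad\mathbf H=\sum_{\pi\in\mathcal A}H(\pi).$$
The elements of $\mathbf H^K$ are harmonic $E$-valued $nq$-forms on $X_K$. The space $\mathbf H^K$ is the orthogonal sum of the spaces $H^{n\times q}_{\cusp}$ of the components of $X_K$.

\subsection{Periods}\label{periods} A special cycle $C$ in $X_K$ is a component of $\widehat D_U\times\{g\}$ modulo its stabilizer in $\SO(U^\perp)(F)$, together with a coefficient $e\in E$ as in \S\ref{setting}. The vector $e$ is fixed by $\SO(U^\perp)$. The projection of the class of the cycle to $\mathbf H^K$ is the vector that represents the \emph{period}
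$$\omega\mapsto\int_C\langle e,*\omega\rangle$$
for the $L^2$ inner product. In \cite{BMM}, products of cycles of smaller codimension with powers of the Euler form are also allowed. They project to zero, because $A(n,\lambda)$ has no cohomology in degree less than $nq$.

Let $\mathbf N\subset\mathbf H$ be the space of forms all of whose periods vanish. This condition does not depend on the level. The part of $\mathbf N^K$ supported on $Y_K$ is the orthogonal complement of $Z(Y_K,E)$.

\begin{thm}\label{dictionary}
Let $\mathcal A_0$ be the set of $\pi\in\mathcal A$ such that $\Theta_n(\pi\otimes\chi)=0$ for every quadratic $\chi$. Then
$$\sum_{\pi\in\mathcal A_0}H(\pi)\subset\mathbf N,$$
with equality if $p>2n$.
\end{thm}

\begin{proof}
The coefficient $e$ is fixed by $H_0$. So a period of $\omega\in H(\pi)$ is the conjugate of an integral $\int_{\Gamma\backslash H_0}f(hg)\,dh$, where $f\in\pi$ is a component of $\omega$. Lemma \ref{vanish} gives the inclusion.

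Now let $p>2n$. The group $G(\A_f)\times\pi_0(\SO(p,q))$ acts on $\mathbf H$, the second factor by reversing the orientation of $q$-planes. By the multiplicity one statement in \S\ref{VZ}, the module $\mathbf H$ is semisimple and its irreducible submodules are the $H(\pi)$. The action permutes special cycles, so $\mathbf N$ is a sum of spaces $H(\pi)$. Each $\chi$ is locally constant on $X_K$ for small $K$. So $H(\pi)\subset\mathbf N$ implies $H(\pi\otimes\chi)\subset\mathbf N$. It remains to show that $\Theta_n(\pi)\neq0$ implies $H(\pi)\not\subset\mathbf N$.

Let $k\leq n$ be minimal with $\Theta_k(\pi)\neq0$. This lift is cuspidal, hence unitary. By density, it is non-zero on a pure tensor $\phi$ whose real components lie in the Fock spaces. At a real place $v\neq v_0$, we may assume that $\phi_v$ is $\SO(m)$-invariant. As $k<m$, these invariants are generated under $U(\g')$ by the Gaussian $\varphi_0$. So we may take $\phi_v=\varphi_0$.

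Proposition \ref{dirac} and \S\ref{fock} now show that $k=n$. They also give $u\in S_\lambda(\C^n)$, $\omega\in H(\pi)$ and a Schwartz function $\varphi$ on $V(\A_f)^n$ such that
$$B(w,w')=\Theta_n\Big(\varphi_{nq,[\lambda]}(u\otimes w)\otimes\bigotimes_{v\mid\infty,\ v\neq v_0}\varphi_0\otimes\varphi,\ \omega(w')\Big)$$
is not identically zero on $W\times W$. This sesquilinear map is $K_0$-invariant. By Schur's lemma, its trace $\Phi=\sum_jB(w_j,w_j)$ over an orthonormal basis of $W$ is a non-zero cusp form. After translating $\varphi$ by an element of $\Mp_{2n}(\A_f)$, we may assume that $\Phi$ is non-zero on $\Mp_{2n}(F_\infty)$.

The form $\omega$ factors through $W$. So $\Phi$ is, up to a non-zero constant, the $L^2$ inner product over $X_K$ of the Funke--Millson theta series with $\omega$. The form $*\omega$ is closed and rapidly decreasing. By \cite[Theorems 7.6 and 7.7]{FM}, in the adelic form \cite[Proposition 9.8]{BMM}, this inner product is a holomorphic Siegel modular form, and its Fourier coefficients of positive definite index are linear combinations of periods of $\omega$. Being cuspidal and non-zero, $\Phi$ has a non-zero coefficient of this kind. So $\omega\notin\mathbf N$.
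\end{proof}

\section{Cusp forms that are not theta lifts}

\begin{thm}\label{exist}
If $p=2n$ or $r(\lambda)\geq a$, then $\mathcal A_0$ is not empty.
\end{thm}

Fix $S$ as in Proposition \ref{global}(2). We first describe three kinds of cuspidal representations from which to build parameters.

\subsection{Dihedral representations}\label{dihedral} Let $M/F$ be a CM quadratic extension in which no place of $S$ splits, with character $\omega_M$. Consider unitary Hecke characters $\xi$ of $M$ whose restriction to $\A^*$ is $\omega_M^m$. The automorphic induction $\rho(\xi)$ is self-dual. It is symplectic if $m$ is odd, and orthogonal with determinant $\omega_M$ if $m$ is even.

The compact group $\prod M_v^*/F_v^*$, the product being over all non-split places, embeds in $\A_M^*/M^*\A^*$. So each of its characters extends. Starting from one $\xi$, we may thus change its components at the real places and at $S$ arbitrarily, subject to the condition on $F_v^*$. We may do this without changing it at any other non-split place.

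In particular, let $t_v>0$ be given at the real places, with $2t_v\equiv m\pmod2$. We can take $\xi_v=(z/|z|)^{\pm2t_v}$, with any signs. Then $\rho(\xi)$ is cuspidal and $\rho(\xi)_v=\delta(t_v)$. For $v\in S$, the parameter $\rho(\xi)_v$ is irreducible unless $\xi_v^2=1$, and it determines $\{\xi_v,\xi_v^{-1}\}$. There are infinitely many choices of $\xi_v$. So $\rho(\xi)_v$ can be made irreducible and different from any finitely many given representations.

\subsection{Artin representations}\label{artin} Let $M_0/F$ be any quadratic extension in which no place of $S$ splits. A split embedding problem with abelian kernel has a proper solution, so $M_0$ lies in a Galois extension of $F$ with group $\mathfrak S_3$. The two-dimensional irreducible representation of this group gives an orthogonal cuspidal representation $\rho_0$ of $\GL(2,\A)$, with determinant $\omega_{M_0}$. At a real place, it is a sum of two quadratic characters. At $v\in S$, it is either irreducible or the sum of two distinct quadratic characters.

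\subsection{Adjoint lifts}\label{adjoint} Let integers $t_v\geq2$ be given at the real places, and fix a finite place $u\notin S$. Let $B$ be a quaternion algebra over $F$ whose set $\Sigma$ of ramified places contains $S$, $u$ and the real places. The compact group $\prod_{v\in\Sigma}B_v^1$ of norm one elements acts freely on the compact space $B^*F_{\infty,+}^*\backslash B_\A^*$. So each of its irreducible representations occurs in an automorphic representation of $B_\A^*$. Choose one that has dimension $t_v$ at each real $v$, is non-trivial at each $v\in S$, and is trivial at $u$.

The Jacquet--Langlands transfer is cuspidal. It has weight $t_v+1$ at the real places, is supercuspidal at $S$, and is a twist of the Steinberg representation at $u$. Let $\tau$ be its adjoint lift to $\GL(3)$ \cite{GJ}. The place $u$ forces $\tau$ to be cuspidal. It is orthogonal with trivial determinant, and $\tau_v=\delta(t_v)\oplus\mathrm{sgn}$ at the real places. For $v\in S$, the parameter $\tau_v$ is a representation of the Weil group with finite non-cyclic image in $\SO(3)$. It is therefore a sum of distinct irreducible orthogonal representations.

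\smallskip
We now prove Theorem \ref{exist}. Since $a=(p-2n)+(q-1)$, the following three cases are exhaustive.

\subsection{The case $p>2n$ and $2\leq a\leq r(\lambda)$} Choose an interval $J\subset\{1,\dots,n\}$ of $a$ indices on which $\lambda$ is constant. At each real place $v$, the $\Lambda_{i,v}$ with $i\in J$ form a segment of step $1$. Its midpoint $t_v$ is at least $a$. It is an integer, because $a\equiv m-1\pmod2$. Let $\tau$ be given by \S\ref{adjoint} for these $t_v$.

Fix $M$ as in \S\ref{dihedral}. For $i\leq n$ with $i\notin J$, choose $\rho_i=\rho(\xi_i)$ with $\rho_{i,v}=\delta(\Lambda_{i,v})$ at the real places. Choose them irreducible and distinct at each place of $S$. Put
$$\Psi=\tau\boxtimes R_a\ \boxplus\ \big(\boxplus_{i\leq n,\ i\notin J}\ \rho_i\big),$$
and add the character $\chi_V\omega_M^{n-a}$ if $m$ is even. The displayed terms have total dimension $3a+2(n-a)=m-1$. So $\Psi$ is a parameter for $G$. It is co-discrete at $S$. At each real place it has infinitesimal character $(\Lambda_{i,v})$, and $m_0=a+1$.

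By Lemma \ref{packet}(1) and Proposition \ref{global}(2), there is a discrete $\pi$ with parameter $\Psi$ that is of type $(n,\lambda)$ at $v_0$. It is trivial at the other real places, because of its infinitesimal character.

We claim that $\pi$ is cuspidal. We may assume that $V$ is isotropic, so that $F=\Q$. We have $q\leq a\leq n$, hence $p-q\geq3$. Suppose that $\pi$ is not cuspidal. Its constant term along a minimal parabolic subgroup among those where it is non-zero gives an embedding
$$\pi\hookrightarrow\sigma_1|\det|^{s_1}\times\dots\times\sigma_k|\det|^{s_k}\rtimes\pi',\qquad k\geq1 .$$
Here the $\sigma_i$ and $\pi'$ are unitary and cuspidal, and the $s_i$ are real. Square integrability forces $s_1<0$ \cite[I.4.11]{MW}.

The representation $\pi'$ has a parameter. Comparing Satake parameters and using \cite{JS}, we see that $\sigma_1|\det|^{s_1}$ is a cuspidal constituent of the isobaric representation attached to $\Psi$. The only non-unitary constituents are twists of $\tau$, so $\sigma_1=\tau$. The infinitesimal character of $\tau_{v_0}|\det|^{s_1}$ has the coordinate $s_1-t_{v_0}<-a$. This contradicts Lemma \ref{exponents}.

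So $\pi\in\mathcal A$. Its parameter has no summand $\chi\boxtimes R_b$ with $b\geq2$. By Lemma \ref{summand}, $\pi\in\mathcal A_0$.

\subsection{The case $p=2n$ and $q\geq2$, or $(p,q)=(2n+1,1)$}\label{tempered} Here $a\geq1$. We take
$$\Psi=\rho_1\boxplus\dots\boxplus\rho_\ell\quad(m\text{ odd}),\qquad
\Psi=\rho_0\boxplus\rho_1\boxplus\dots\boxplus\rho_{\ell-1}\quad(m\text{ even}).$$
For $i\geq1$, the representation $\rho_i$ is induced from a field $M_i$ as in \S\ref{dihedral}, and $\rho_{i,v}=\delta(\Lambda_{i,v})$ at the real places.

If $m$ is even, we choose the $M_i$ so that $\chi_V\prod_{i\geq1}\omega_{M_i}$ is non-trivial at each $v\in S$. This is possible by varying $M_1$, since $F_v^*$ has at least four quadratic characters. This character defines a field $M_0$, and $\rho_0$ is given by \S\ref{artin}. Then $\Psi$ has determinant $\chi_V$.

For either parity, we choose the $\rho_i$ with $i\geq1$ one after the other so that $\Psi$ is co-discrete at $S$. Lemma \ref{packet}(2) and Proposition \ref{global}(2) give a discrete $\pi$ with parameter $\Psi$, of type $(n,\lambda)$ at $v_0$ and trivial at the other real places. It is tempered at infinity, hence cuspidal \cite{Wa}. Its parameter has no summand $\chi\boxtimes R_b$. By Lemma \ref{summand}, $\pi\in\mathcal A_0$.

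\subsection{The case $(p,q)=(2n,1)$} Here $a=0$ and $\ell=n\geq2$. We construct $\pi\in\mathcal A$ as in \S\ref{tempered}, with $\rho_i=\rho(\xi_i)$ and a single field $M$. Lemma \ref{summand} gives $\Theta_j(\pi\otimes\chi)=0$ for $j<n$. To deal with $j=n$, we choose $\xi_1$ and $\xi_2$ with more care.

Fix a non-trivial character $\psi_M$ of $\A_M/(M+\A)$. We use the standard properties of the local root numbers $\varepsilon(\xi_v)=\varepsilon(1/2,\xi_v,\psi_{M,v})$ of characters that extend $\omega_{M,v}$; see \cite[\S5]{GGP}. They are signs. At a split place, the product over the two places of $M$ is $1$. At a real place, $\varepsilon(\xi_v^{-1})=\xi_v(-1)\varepsilon(\xi_v)=-\varepsilon(\xi_v)$. For $\chi$ quadratic, put $\chi_M=\chi\circ N_{M/F}$. This character is trivial on $\A^*$ and at the infinite places.

Let $v\in S$. There are finitely many functions from the quadratic characters of $F_v^*$ to $\{\pm1\}$, and infinitely many $\xi_v$. So we can choose $\xi_{1,v}$ and $\xi_{2,v}$, inducing distinct irreducible representations, such that
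$$\varepsilon(\xi_{1,v}\chi_{M,v})=\varepsilon(\xi_{2,v}\chi_{M,v})\qquad\text{for every quadratic }\chi_v .$$
By \S\ref{dihedral}, we can also arrange that $\xi_{2,v_0}=\xi_{1,v_0}^{-1}$, and that $\xi_{2,v}=\xi_{1,v}$ at every non-split place outside $S\cup\{v_0\}$. Then, for every quadratic $\chi$, the characters $\xi_1\chi_M$ and $\xi_2\chi_M$ have opposite global root numbers. One of their $L$-functions vanishes at $1/2$. Hence so does the partial $L$-function
$$L^{S'}(s,\pi\times\chi)=\prod_iL^{S'}(s,\xi_i\chi_M).$$

The parameter $\Psi$ is trivial on $\SL_2(\C)$ and bounded at every place. By \cite[Theorem 1.2]{Is}, each $\pi_v$ lies in the $L$-packet of $\Psi_v$, and so is tempered. Its local $L$-factors are then holomorphic for $\mathrm{Re}(s)>0$ \cite{Ya}. Thus $L(1/2,\pi\times\chi)=0$. Proposition \ref{theta}(3) gives $\Theta_n(\pi\otimes\chi)=0$, so $\pi\in\mathcal A_0$. This completes the proof of Theorem \ref{exist}.\qed

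\section{Main theorem}

\subsection{Proof of Theorem \ref{main}: (2) implies (1)} Assume that $p>2n$ and $r(\lambda)<a$. In particular $a\geq2$. Let $\pi\in\mathcal A$ have parameter $\Psi=\boxplus\,\mu_i\boxtimes R_{b_i}$.

By Proposition \ref{global}(1) and Lemma \ref{packet}(1), $\Psi_{v_0}$ contains $\epsilon\boxtimes R_a$. Its other irreducible summands involve only representations $R_c$ with $c\leq r(\lambda)<a$. So exactly one $b_i$, say $b_1$, is equal to $a$, and the others are smaller. Moreover $\mu_{1,v_0}=\epsilon$. Thus $\mu_1$ is a quadratic character $\chi$.

We have
$$L^S(s,\pi\times\chi)=\prod_i\prod_{j=0}^{b_i-1}L^S\Big(s-\frac{b_i-1}2+j,\ \mu_i\otimes\chi\Big).$$
One factor is $\zeta_F^S(s-\frac{a-1}2)$. For $\mathrm{Re}(s)\geq\frac{a+1}2$, every other factor is evaluated at a point of real part at least $3/2$, where its Euler product converges absolutely \cite{JS}. So $L^S(s,\pi\times\chi)$ has a pole at $\frac{a+1}2=\frac m2-n$ and is holomorphic to the right of it. Proposition \ref{theta}(2) gives $\Theta_n(\pi\otimes\chi)\neq0$.

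Hence $\mathcal A_0$ is empty. By Theorem \ref{dictionary}, $\mathbf N=0$, which is (1).

\subsection{End of the proof of Theorem \ref{main}} Assume that (2) fails. Theorems \ref{exist} and \ref{dictionary} give $\pi\in\mathcal A$ with $H(\pi)\subset\mathbf N$. After a translation by $G(\A_f)$, some $\omega\in H(\pi)$ is non-zero on $D\times\{1\}$. Each translate of this form on $D$ by an element of $G(F)\cap G_0$ defines, for all small $K$, a class in $H^{n\times q}_{\cusp}(Y_K,E)$ orthogonal to $Z(Y_K,E)$.

These translates span a space of infinite dimension. Otherwise, as $G(F)\cap G_0$ is dense in $G_0$, a non-zero component of $\omega$ would be a function on $G_0$ whose left translates span a finite-dimensional space. The same would then hold for its right translates. This is impossible, since $A(n,\lambda)$ has infinite dimension. So (1) fails, and the codimension is unbounded.\qed

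\subsection{Proof of Theorem \ref{span}} Let $\pi\in\mathcal A$. Propositions \ref{theta}(1) and \ref{dirac} give $\Theta_j(\pi\otimes\chi)=0$ for all $j<n$ and all $\chi$. By Proposition \ref{theta}(3), $\pi$ lies outside $\mathcal A_0$ if and only if some $L(s,\pi\times\chi)$ has a pole at $m/2-n$.

This condition depends only on the isomorphism class of $\pi$. So $\mathbf H$ is the orthogonal sum of $\sum_{\pi\in\mathcal A_0}H(\pi)$ and $\sum_{\pi\notin\mathcal A_0}H(\pi)$. By Theorem \ref{dictionary}, the first space is $\mathbf N$. The $K$-invariants of the second are therefore the span of the special cycles of $X_K$. It remains to restrict to $Y_K$.\qed

\part{Applications}

\section{Hyperbolic manifolds and Shimura varieties}

\subsection{Notations} In this section $V$ is anisotropic. So $Y_K$ is compact and all its cohomology is cuspidal.

\subsection{Proof of Theorem \ref{hyp}} By \cite{VZ}, a cohomological module of $\SO_0(p,1)$ has a Levi subgroup that is the product of a compact group and some $\SO_0(p-2k,1)$. Its cohomology lies in degrees $k$ and $p-k$. As $n\leq p/2$, we get $H^n(Y_K,E)=H^{n\times1}_{\cusp}(Y_K,E)$. For $q=1$, condition (2) of Theorem \ref{main} is $r(\lambda)<p-2n$.\qed

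\subsection{Proof of Theorem \ref{shim}} Let $\mathfrak l\oplus\mathfrak u$ be the parabolic subalgebra of a module with cohomology in $E$. It is the stabilizer of an isotropic flag compatible with $V_+\oplus V_-$. The quotient $E/\mathfrak uE$ is a line, and $\lambda_1>\dots>\lambda_n>0$. So the flag begins with a complete flag in an isotropic space $I$ of dimension $n$.

If $I$ meets $V_-$, then the Levi subgroup is compact and the cohomology lies in degree $p>2n$. Otherwise $I\subset V_+$ and $\mathfrak u\cap\p\supset I\otimes V_-$. The cohomology then starts in degree at least $2n$, with equality only for $A(n,\lambda)$. Hence $H^{2n}(Y_K,E)=H^{n\times2}_{\cusp}(Y_K,E)$. Finally $r(\lambda)=1$ and $m-1=p+1>2n+1$, so Theorem \ref{main} applies.\qed

\begin{thebibliography}{BLMM}

\bibitem[AJ]{AJ} J. Adams and J. Johnson, \emph{Endoscopic groups and packets of non-tempered representations}, Compositio Math. 64 (1987).

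\bibitem[AMR]{AMR} N. Arancibia, C. Moeglin and D. Renard, \emph{Paquets d'Arthur des groupes classiques et unitaires}, Ann. Fac. Sci. Toulouse 27 (2018).

\bibitem[Ar1]{Ar0} J. Arthur, \emph{A stable trace formula III}, Ann. of Math. 158 (2003).

\bibitem[Ar2]{Ar} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publications 61, 2013.

\bibitem[AG+]{AG} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

\bibitem[BLMM]{BLMM} N. Bergeron, Z. Li, J. Millson and C. Moeglin, \emph{The Noether--Lefschetz conjecture and generalizations}, Invent. Math. 208 (2017).

\bibitem[BMM]{BMM} N. Bergeron, J. Millson and C. Moeglin, \emph{Hodge type theorems for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not. (2017); arXiv:1110.3049.

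\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.

\bibitem[CZ]{CZ} R. Chen and J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, arXiv:2103.07956.

\bibitem[FM]{FM} J. Funke and J. Millson, \emph{Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms}, Amer. J. Math. 128 (2006).

\bibitem[GGP]{GGP} W. T. Gan, B. Gross and D. Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{The Shimura--Waldspurger correspondence for $\mathrm{Mp}_{2n}$}, Ann. of Math. 188 (2018).

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ec. Norm. Sup. 11 (1978).

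\bibitem[GJS]{GJS} D. Ginzburg, D. Jiang and D. Soudry, \emph{Poles of $L$-functions and theta liftings for orthogonal groups}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Ho]{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. 2 (1989).

\bibitem[Is]{Is} H. Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups}, arXiv:2301.12143.

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem[KV]{KV} M. Kashiwara and M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).

\bibitem[Ko]{Ko} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).

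\bibitem[KM]{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem[La]{La} J.-P. Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

\bibitem[Mi]{Mi} J. Millson, \emph{The cohomology with local coefficients of compact hyperbolic manifolds}, arXiv:math/0306296.

\bibitem[Moe]{Moe} C. Moeglin, \emph{Non nullit\'e de certains rel\`evements par s\'eries th\^eta}, J. Lie Theory 7 (1997).

\bibitem[MR]{MR} C. Moeglin and D. Renard, \emph{Sur les paquets d'Arthur des groupes classiques r\'eels}, J. Eur. Math. Soc. 22 (2020).

\bibitem[MW]{MW} C. Moeglin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem[OM]{OM} O. T. O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.

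\bibitem[Pr]{Pr} T. Przebinda, \emph{The duality correspondence of infinitesimal characters}, Colloq. Math. 70 (1996).

\bibitem[Ra]{Ra} S. Rallis, \emph{On the Howe duality conjecture}, Compositio Math. 51 (1984).

\bibitem[Ta]{Ta} O. Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21 (2019).

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\bibitem[Wa]{Wa} N. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman, 1984.

\bibitem[Wu]{Wu} C. Wu, \emph{Theta correspondence and simple factors in global Arthur parameters}, Algebra Number Theory 18 (2024).

\bibitem[Xu]{Xu} B. Xu, \emph{On Moeglin's parametrization of Arthur packets for $p$-adic quasisplit $\mathrm{Sp}(N)$ and $\mathrm{SO}(N)$}, Canad. J. Math. 69 (2017).

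\bibitem[Ya]{Ya} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).

\end{thebibliography}

\end{document}
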